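\documentclass[letterpaper,DIV=13]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbf S}

\title{Stability of the gapless phase of the Heisenberg chain through a robust Lee--Yang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin-$1/2$ Heisenberg antiferromagnetic chain remains gapless and undimerized under every sufficiently small finite-range perturbation which preserves translations, spin rotations and time reversal. The perturbed chain has exactly one periodic ground state, and none of its ground states is gapped. In particular, the frustrated $J_1$--$J_2$ chain can dimerize only beyond a strictly positive threshold. Dimerization is also excluded in a neighborhood of every XXZ chain with $\Delta>0$. The results follow from a Lee--Yang theorem for the staggered field which allows perturbations of arbitrary sign, whose size need not shrink with the field. No use is made of integrability, reflection positivity or the absence of a sign problem.
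\end{abstract}

\section{Introduction}

A chain of half-odd-integer spins with translation and rotation symmetry cannot have a unique gapped ground state \cite{LSM,AL}. Typically it either dimerizes or is gapless. For the antiferromagnetic chains with singlet-projection interaction, Aizenman and Nachtergaele \cite{AN} turned this alternative into a dichotomy. Aizenman, Duminil-Copin and Warzel \cite{ADW} showed that dimerization occurs for all $S>1/2$. The remaining case $S=1/2$ is the Heisenberg chain, which corresponds to the last continuous transition, $Q=4$, of the planar Potts model.

The Heisenberg chain thus sits on a threshold. In its loop representation, any increase of the loop weight produces dimerization, and any easy-axis anisotropy produces N\'eel order \cite{ADW}. This raises the question whether the gapless alternative describes a \emph{phase}, that is, an open set of symmetric interactions. Our purpose is to show that it does.

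\subsection{The frustrated Heisenberg chain}

Let $\bS_x=(S^1_x,S^2_x,S^3_x)$, $x\in\Z$, be spin-$1/2$ operators. The standard model of frustration in one dimension is
\begin{equation}\label{J1J2}
H=\sum_x \big(\bS_x\cdot\bS_{x+1}+J_2\,\bS_x\cdot\bS_{x+2}\big).
\end{equation}
At $J_2=1/2$ it has two exactly dimerized ground states \cite{MG}. Haldane \cite{Hal} predicted that it is gapless and undimerized up to a positive threshold, which numerical work places at $J_2\approx0.2411$ \cite{ON,Egg}. The prediction rests on the sign of a marginal coupling, so it involves all length scales, however small $J_2$ is.

To our knowledge the prediction has not been proved for any $J_2>0$. For such couplings the Bethe ansatz, the standard loop representation and the usual reflection positivity are all lost. Constructive renormalization treats non-integrable chains near the free-fermion point \cite{BM,Mas}, which is far from \eqref{J1J2}. The probabilistic results on the critical XXZ line, see \cite{DLM,Ryan}, concern the nearest-neighbor model.

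We consider the more general Hamiltonians
\begin{equation}\label{H}
H=H_\Delta+\sum_I\Phi_I,\qquad H_\Delta=\sum_x\big(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1}\big).
\end{equation}
Here $I$ runs over the finite intervals with at least two sites, and $\Phi_I$ is supported in $I$. The range of $\Phi$ is at most $r$ if $\Phi_I=0$ for $|I|>r$. Time reversal is the antilinear automorphism $A\mapsto A^\Theta$ with $\bS_x^\Theta=-\bS_x$. We call an operator \emph{even} if $A^\Theta=A$, and \emph{neutral} if it commutes with the total spin in direction $3$. Its translate by $x$ is written $A_x$.

A state $\omega$ of the infinite chain is a \emph{ground state} if $\omega(A^*[H,A])\ge0$ for all local $A$. It is \emph{gapped} if for some $\gamma>0$ and all local $A$
\begin{equation}\label{gap}
\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).
\end{equation}
It is \emph{periodic} if it is invariant under some nonzero translation.

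\begin{theorem}\label{thm:main1}
For every $r$ there is $\varepsilon>0$ with the following property. Let $\Delta=1$, and let $\Phi$ be a translation invariant interaction of range at most $r$ whose terms are self-adjoint, even, invariant under all spin rotations, and of norm at most $\varepsilon$. Then:
\begin{enumerate}
\item $H$ has exactly one periodic ground state $\omega$. In particular, $\omega$ is invariant under translations, spin rotations and time reversal.
\item Every ground state $\omega'$, periodic or not, satisfies for all local $A$
\begin{equation}\label{cesaro}
\lim_{L\to\infty}\frac1L\sum_{x=1}^L|\omega'(A_x)-\omega(A)|=0 .
\end{equation}
\item No ground state of $H$ is gapped.
\end{enumerate}
\end{theorem}

The theorem applies to \eqref{J1J2} for all sufficiently small $|J_2|$, and so confirms that Haldane's threshold is positive. It applies equally to weak further-neighbor couplings of either sign, and to weak four-spin terms such as those of the $J$--$Q$ chain \cite{TS}. Besides dimerization, it excludes N\'eel order and spontaneous breaking of time reversal.

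\subsection{The anisotropic chain}

Without rotation symmetry, N\'eel order is possible, and it does occur for $\Delta>1$. The next result says that it cannot be replaced or accompanied by dimerization.

\begin{theorem}\label{thm:main2}
For every $\Delta>0$ and $r$ there is $\varepsilon>0$ with the following property. Let $\Phi$ be a translation invariant interaction of range at most $r$ whose terms are self-adjoint, even, neutral, and of norm at most $\varepsilon$. Then all periodic ground states of $H$ agree on all self-adjoint, even, neutral local operators. In particular, in each of them $\omega(\bS_x\cdot\bS_{x+1})$ is independent of $x$.
\end{theorem}

\subsection{A Lee--Yang theorem which survives perturbations}

Introduce the staggered spins and their sum,
\[
\sigma_x=2(-1)^xS^3_x,\qquad M_\Lambda=\sum_{x\in\Lambda}\sigma_x .
\]
For a Hamiltonian or an interaction, the subscript $\Lambda$ denotes the sum of the terms contained in $\Lambda$. Both theorems are derived from the following statement.

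\begin{theorem}\label{thm:LY}
For every $\Delta>0$ there are $\tau>0$ and $\varepsilon_2,\varepsilon_3,\ldots>0$ with the following property. Let $\Lambda=\{1,\dots,2^n\}$ and $0<h\le1$. Let $\Phi$ and $\Psi$ be interactions with neutral terms, not necessarily self-adjoint or periodic, such that
\[
\Phi_I^\Theta=\Phi_I,\qquad \|\Phi_I\|\le\varepsilon_{|I|},\qquad \|\Psi_I\|\le h\tau\,\varepsilon_{|I|}.
\]
Then for every positive integer multiple $\beta$ of $\tau$,
\[
\tr\exp\big[-\beta\big(H_{\Delta,\Lambda}+\Phi_\Lambda+\Psi_\Lambda-hM_\Lambda\big)\big]\ne0 .
\]
\end{theorem}

Since $i\sigma_x$ is even, a small imaginary part of the field can be included in $\Phi$. The essential point is that the bound on $\Phi$ does not involve $h$.

The Lee--Yang theorem \cite{LY} was extended to quantum spins by Asano \cite{Asano} and by Suzuki and Fisher \cite{SF}. It has recently been used to obtain spectral gaps in a field \cite{RT,BGLW}, and a version for a class of interacting fermions was proved in \cite{RMZT}. These works concern interactions of a prescribed form, and the spin theorems require sign conditions which fail for $J_2>0$. What is new in Theorem~\ref{thm:LY} is that $\Phi$ is arbitrary.

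The idea of the proof is to use the Ising part of $H_\Delta$ as a reserve. We write the Gibbs operator at a small inverse temperature $\tau$ as a product of ferromagnetic Ising factors in the variables $\sigma_x$, each multiplied by a quasi-local error. An Ising coupling of strength $\tau$ can absorb an even error of size roughly $\tau^k$ spread over $k$ bonds. The errors caused by the non-commuting terms of $H_\Delta$ have exactly this borderline size. The argument closes because, for the Jordan--Wigner fermions, a Cauchy--Schwarz inequality gains a factor $\sqrt\tau$ on each of these errors.

Several ingredients have known origins. Semigroups which expand an indefinite metric appear in work on the fermion sign problem \cite{Wang,Wei}. The way Ising couplings act on zero-free polynomials goes back to \cite{Asano,LS}. The absorption step is in the spirit of Nuij's openness theorem for hyperbolic polynomials \cite{Nuij}, and the commutator estimates follow Araki \cite{Araki}.

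\section{A fermionic notion of stability}

\subsection{Gaussian operators}

Fix an interval $I$ of $n$ sites, and let $\A_I$ be the algebra of neutral operators supported in $I$. Put
\[
\pi^\pm_x=\tfrac12(1\pm\sigma_x),\qquad \Pi_I=\prod_{x\in I}\pi_x^+ ,
\]
so that $\Pi_I$ projects onto a N\'eel configuration. For $P,Q\subset I$ with $|P|=|Q|$, let $e_{P,Q}$ be the product of $\pi_x^-$ over $P\cap Q$, of $S_x^+$ over $P\setminus Q$, of $S_x^-$ over $Q\setminus P$, and of $\pi_x^+$ over the other sites. These are the matrix units of $\A_I$.

The Jordan--Wigner fermions $c_x=S_x^-\prod_{y<x}(-2S_y^3)$ identify $\A_I$ with the number-preserving operators on the Fock space over $\C^I$. Let $\Gamma(g)$ be the second quantization of $g\in GL(\C^I)$. Its matrix elements are the minors of $g$. Up to signs, these are the Pl\"ucker coordinates of the graph $\{(u,gu)\}\subset\C^I\oplus\C^I$. This identifies $\A_I$ with $\bigwedge^n(\C^I\oplus\C^I)$, so that every $n$-plane defines an operator up to a scalar. Multiplication by $\Gamma(g)$ from the left or from the right moves the plane by
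\begin{equation}\label{moves}
(u,v)\mapsto(u,gv)\qquad\text{or}\qquad(u,v)\mapsto(g^{-1}u,v),
\end{equation}
respectively.

Let $J=\operatorname{diag}((-1)^x)$. Set $(y_x,y'_x)=(v_x,u_x)$ for even $x$, and $(y_x,y_x')=(u_x,v_x)$ for odd $x$. Consider the Hermitian form
\[
q(u,v)=\langle v,Jv\rangle-\langle u,Ju\rangle=\|y\|^2-\|y'\|^2 .
\]
The $n$-planes on which $q$ is positive definite are the planes $y'=Zy$ with $\|Z\|<1$. For any $n\times n$ matrix $Z$, the operator of the plane $y'=Zy$ is
\begin{equation}\label{GammaZ}
\Gamma_Z=\sum_{P,Q}\pm\det(Z_{P,Q})\,e_{P,Q},\qquad \Gamma_0=\Pi_I .
\end{equation}
The signs do not depend on $Z$ and will play no role. We need four facts.
\begin{enumerate}
\item[(a)] Multiplying $\Gamma_Z$ by $\pi^+_x+z\pi_x^-$ on one side multiplies row $x$ of $Z$ by $z$. On the other side it multiplies column $x$ by $z$.
\item[(b)] If $Z=Z'\oplus\operatorname{diag}(z_x)$, with $Z'$ living on a possibly empty subinterval, then $\Gamma_Z=\Gamma_{Z'}\prod_x(\pi_x^++z_x\pi_x^-)$.
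\item[(c)] If $U$ is unitary, then $\Gamma_U^\Theta=\mu\,\Gamma_U$ with $|\mu|=1$.
\item[(d)] If $\|Z\|<1$, then $\tr\Gamma_Z\ne0$.
\end{enumerate}
Fact (a) is read off from \eqref{GammaZ}. For (b) and (c) we may assume that the plane is the graph of an invertible $g$, since such $Z$ are dense among all matrices and among the unitaries. Then (b) is the multiplicativity of $\Gamma$ under direct sums. Since $c_x^\Theta=\pm(-1)^xc_x^*$ with a fixed sign, we have
\[
\Gamma(g)^\Theta=\overline{\det g}\;\Gamma\big(J(g^*)^{-1}J\big).
\]
For unitary $Z$ the form $q$ vanishes on the plane, so $g^*Jg=J$, and (c) follows. Finally, $\tr\Gamma(g)=\det(1+g)$ shows that the trace is, up to a constant, the wedge product with the plane $\{(u,-u)\}$. As $q$ vanishes on that plane, it is transversal to every positive plane. This gives (d).

\subsection{Stable functionals}

We call a linear functional $\varphi$ on $\A_I$ \emph{stable} if either $\varphi=0$, or $\varphi(\Gamma_Z)\ne0$ for all $\|Z\|<1$. The $\Gamma_Z$ span $\A_I$, so by Hurwitz's theorem limits of stable functionals are stable. By (d) the trace is stable. We write $\varphi^\Theta(A)=\overline{\varphi(A^\Theta)}$.

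We shall use that a function holomorphic near the closed ball $\|Z\|\le1$ attains its maximal modulus there on the unitaries. This follows from the singular value decomposition and the maximum principle for polydiscs. We also need a quantitative form of the two-spin Lee--Yang theorem.

\begin{lem}\label{lem:two}
Suppose that $1+bz+cw+dzw$ has no zeros with $|z|,|w|<1$. Let $\alpha=1+|c|^2-|b|^2-|d|^2$, which is the mean of $|1+cw|^2-|b+dw|^2$ over $|w|=1$. Then for $0\le k\le1$,
\[
|1+k(b+c)+d|\ge\tfrac14k(1-k)\,\alpha .
\]
\end{lem}

\begin{proof}
The hypothesis gives $|b|,|c|,|d|\le1$ and $|1+b|\ge|c+d|$. Hence
\begin{align*}
|1+kb|^2-|kc+d|^2&=k\big(|1+b|^2-|c+d|^2\big)+(1-k)\big(k\alpha+(1-k)(1-|d|^2)\big)\\
&\ge k(1-k)\alpha .
\end{align*}
Now use $|1+kb|+|kc+d|\le4$ and the triangle inequality.
\end{proof}

\begin{lem}\label{lem:stable}
Let $\varphi$ be stable on $\A_I$.
\begin{enumerate}
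\item The functionals $\varphi(G\,\cdot)$ and $\varphi(\cdot\,G)$ are stable if $G=\Gamma_Z$ with $\|Z\|\le1$, or if $G=e^{\theta\sigma_x\sigma_y}$ with $\theta\ge0$.
\item The restriction of $\varphi$ to a subinterval is stable.
\item $|\varphi(e_{P,Q})|\le|\varphi(\Pi_I)|$ for all $P,Q$.
\item If $\varphi(\Gamma_Z)\neq0$ for all $\|Z\|\le1$, then $|\varphi^\Theta(\Gamma_Z)|\le|\varphi(\Gamma_Z)|$ for these $Z$, and $\varphi+\mu\varphi^\Theta$ is stable for $|\mu|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\varphi\neq0$.

1. If $\|Z\|<1$ and its plane is the graph of an invertible $g$, then $g^*Jg>J$. Both maps \eqref{moves} then increase $q$, and so preserve positive planes. General $Z$ are limits of these. For the Ising factor, fix $\|Z\|<1$. By (a), the polynomial
\[
\varphi\big((\pi_x^++z\pi_x^-)(\pi_y^++w\pi_y^-)\Gamma_Z\big)
\]
has no zeros with $|z|,|w|\le1$. After normalization it therefore has $\alpha>0$. Lemma~\ref{lem:two} with $k=e^{-2\theta}$ gives $\varphi(e^{\theta\sigma_x\sigma_y}\Gamma_Z)\ne0$ for $\theta>0$. Right multiplication is treated in the same way.

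2. Use (b) and let $z_x\uparrow1$.

3. Choose a bijection from $P$ to $Q$. Let $Z$ have the entry $\zeta$ at the matched positions and zeros elsewhere. The polynomial $\zeta\mapsto\varphi(\Gamma_Z)$ has no zeros in the unit disc. Its constant term is $\varphi(\Pi_I)$, and its top coefficient is $\pm\varphi(e_{P,Q})$.

4. By (c), the ratio $\varphi^\Theta(\Gamma_Z)/\varphi(\Gamma_Z)$ has modulus one on the unitaries. Apply the maximum principle. The case $|\mu|=1$ is a limit of the cases $|\mu|<1$.
\end{proof}

\section{What an Ising coupling can absorb}

In this section $B$ is an interval with a distinguished site $o$, the \emph{root}. For a bond $b=\{x,x+1\}$ we write $\sigma_b=\sigma_x\sigma_{x+1}$. We fix
\[
D=\exp\Big(\sum_{b\subset B}\theta_b\sigma_b\Big),\qquad 0<\theta_b\le1 .
\]

\subsection{Pinning one spin controls all local insertions}

For stable $\varphi$, parts 2 and 3 of Lemma~\ref{lem:stable} give $|\varphi(\pi_y^-)|\le|\varphi(\pi_y^+)|$. Hence
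\begin{equation}\label{field}
|\varphi(e^{\theta\sigma_y})|\ge2\theta\,|\varphi(\pi_y^+)|\qquad(\theta\ge0).
\end{equation}
Next to a site carrying $\pi^+$, the coupling $e^{\theta_b\sigma_b}$ acts as such a field. We apply \eqref{field} site by site, moving outward from the root, and absorb all other factors into the functional. For every interval $I'\ni o$ this gives
\begin{equation}\label{pin}
|\varphi(D\pi_o^+)|\ge\Big(\prod_{b\subset I'}\theta_b\Big)\,|\varphi(D'\,\Pi_{I'})|,
\end{equation}
where $D'$ contains the couplings of the bonds not contained in $I'$. Taking $I'=B$, we see that $\varphi(D\pi_o^+)\ne0$ whenever $\varphi\ne0$.

Let $I\ni o$ be an interval. We say that $O\in\A_I$ \emph{ends in a hop} if there are an interval $I'\ni o$ and a site $y$ adjacent to $I'$ such that $O$ anticommutes with $\sigma_y$, and one of the following holds:
\begin{itemize}
\item $I=I'\cup\{y\}$;
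\item $I=I'\cup\{y,y'\}$, where $y'$ is the next site beyond $y$, and $O$ commutes with $\sigma_{y'}$.
\end{itemize}

\begin{lem}\label{lem:pin}
There is an absolute constant $C_0\ge1$ with the following property. Let $\varphi$ be stable on $\A_B$, and let $I\subset B$ be an interval with $o\in I$ and $|I|\ge2$. Let $O\in\A_I$, and let $Y\in\A_{\{o\}}$ with $\|Y\|\le1$. Then
\begin{equation}\label{crude}
|\varphi(ODY)|\le\|O\|\Big(\prod_{b\subset I}\frac{C_0}{\theta_b}\Big)\,|\varphi(D\pi_o^+)| .
\end{equation}
If $O$ ends in a hop, the right side may be multiplied by $\max_b\sqrt{\theta_b}$.
\end{lem}

\begin{proof}
We absorb into $\varphi$ the couplings of the bonds not contained in $I$, and then restrict to $I$. So we may assume $B=I$, and also $\varphi\ne0$. The operator $ODY$ is a combination of at most $4^{|I|}$ matrix units, with coefficients bounded by $e^{|I|}\|O\|$. Thus \eqref{crude} follows from Lemma~\ref{lem:stable}(3) and \eqref{pin} with $I'=I$.

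Suppose now that $O$ ends in a hop, and first that $y'$ is present. Let $\theta_1$ be the coupling between $I'$ and $y$, and $\theta_2$ the one between $y$ and $y'$. Only those $e_{P,Q}$ occur in which $y$ belongs to exactly one of $P,Q$, while $y'$ belongs to both or to neither. Assume $y\in P\setminus Q$; in the other case, transpose the matrix below.

Choose $x\in Q\cap I'$ and a bijection from $P\cap I'$ to $(Q\cap I')\setminus\{x\}$. Let $Z$ have the entry $\zeta$ at the matched positions, $\xi$ at $(y,x)$, $z$ at $(y,y)$, $w$ at $(y',y')$, and zeros elsewhere. Then
\[
\|Z\|\le\max\Big\{|\zeta|,\,|w|,\,\sqrt{|z|^2+|\xi|^2}\Big\},\qquad
\varphi(\Gamma_Z)=p_0(w)+zp_1(w)+\xi p_2(w).
\]
Each $p_j$ is affine in $w$ and polynomial in $\zeta$, of degree at most $|I|$. Up to sign, $\varphi(e_{P,Q})$ is one of the coefficients of $p_2$.

Fix $|\zeta|<1$. Stability implies $a:=p_0(0)\ne0$ and the Cauchy--Schwarz inequality
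\begin{equation}\label{CS}
|p_1(w)|^2+|p_2(w)|^2\le|p_0(w)|^2\qquad(|w|\le1).
\end{equation}
Put $u=e^{-2\theta_1}$ and $k=e^{-2\theta_2}$, and write $p_0+uzp_1=a(1+bz+cw+dzw)$. Let $\|p_2\|$ be the $L^2$ norm of $p_2$ on the circle $|w|=1$. By \eqref{CS}, the number $\alpha$ of Lemma~\ref{lem:two} satisfies
\[
\alpha\ge1-u^2+u^2\|p_2\|^2/|a|^2 .
\]
Therefore $F(\zeta):=a\,(1+k(b+c)+d)$ does not vanish, and with absolute constants $c_1,c_2>0$,
\begin{equation}\label{gain}
|F(\zeta)|\ge c_1\theta_2\big(\theta_1|a|+\|p_2\|^2/|a|\big)\ge c_2\,\theta_2\sqrt{\theta_1}\,\|p_2\| .
\end{equation}
Since $F$ is a polynomial of degree at most $|I|$ without zeros in the unit disc, $|F(\zeta)|\le2^{|I|}|F(0)|$ there. By (b),
\[
F(0)=e^{-\theta_1-\theta_2}\varphi(D'\Pi_{I'}).
\]
Cauchy's estimate in $\zeta$, together with \eqref{pin}, now gives
\[
|\varphi(e_{P,Q})|\le\frac{2^{|I|}|F(0)|}{c_2\theta_2\sqrt{\theta_1}}\le\frac{2^{|I|}\sqrt{\theta_1}}{c_2\prod_{b\subset I}\theta_b}\,|\varphi(D\pi_o^+)| .
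\]

If $y'$ is absent, there is no variable $w$, and we take $F=p_0+up_1$. In place of \eqref{gain}, inequality \eqref{CS} gives
\[
|F|\ge(1-u)|p_0|+\frac{u|p_2|^2}{2|p_0|}\ge c_2\sqrt{\theta_1}\,|p_2| .
\]
The rest of the argument is unchanged.
\end{proof}

\subsection{Absorption of even errors}

The next lemma is the reason why no field is needed to compensate $\Phi$.

\begin{lem}\label{lem:absorb}
Let $W\in\A_B$ be even, and suppose that
\[
|\varphi(WD\pi_o^+)|\le\tfrac12|\varphi(D\pi_o^+)|
\]
for all stable $\varphi$ on $\A_B$. Then $\psi((1+W)D\,\cdot)$ is stable for every stable $\psi$.
\end{lem}

\begin{proof}
Let $\psi\ne0$ be stable, and let $\delta>0$. Put
\[
\psi'=\psi(e^{\delta M_B}\cdot e^{\delta M_B}),\qquad \chi=\psi'(e^{\delta M_B}\,\cdot).
\]
By (a), neither $\psi'(\Gamma_Z)$ nor $\chi(\Gamma_Z)$ vanishes on the closed ball. It suffices to prove the claim for $\chi$ and then let $\delta\to0$. For $s\in[0,1]$, let $X_s=(1+sW)D$, which is even, and let $P_s(Z)=\chi(X_s\Gamma_Z)$.

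We first show that $P_s$ has no zeros on the unitaries. Suppose that $P_s(U)=0$. By (c), also $\chi^\Theta(X_s\Gamma_U)=0$. Moreover, $\chi^\Theta(X_s\sigma_o\Gamma_U)$ and $\chi(X_s\sigma_o\Gamma_U)$ have the same modulus. Hence for a suitable $|\mu|=1$, the functional
\[
\varphi=(\chi+\mu\chi^\Theta)(\cdot\,\Gamma_U)
\]
vanishes on both $X_s$ and $X_s\sigma_o$, and thus on $X_s\pi_o^+$. It is stable by Lemma~\ref{lem:stable}. It is also nonzero. Indeed,
\[
\varphi(\Pi_B)=e^{\delta|B|}\,\psi'(\Pi_B\Gamma_U)+\mu\, e^{-\delta|B|}\,\psi'^{\,\Theta}(\Pi_B\Gamma_U).
\]
By (a), $\Pi_B\Gamma_U=\Gamma_Z$ for some $\|Z\|\le1$, so Lemma~\ref{lem:stable}(4) shows that the first term is strictly larger in modulus. The hypothesis and \eqref{pin} now give
\[
|\varphi(X_s\pi_o^+)|\ge\tfrac12|\varphi(D\pi_o^+)|>0,
\]
a contradiction.

Consider the set of $s$ for which $P_s$ has no zeros in the open ball. It contains $0$ by Lemma~\ref{lem:stable}(1), and it is closed by Hurwitz's theorem. For $s$ in this set, apply the maximum principle to $1/P_s$ on balls of radius tending to one. This shows that $|P_s|\ge\min_U|P_s(U)|>0$ on the whole closed ball. The set is therefore also open, and so it contains $s=1$.
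\end{proof}

\section{Proof of the Lee--Yang theorem}

In this section the constants $C$ depend only on $\Delta$. Let
\[
K=-H_{\Delta}-\Phi-\Psi+hM .
\]
The part of $-H_\Delta$ on the bond $b=\{x,x+1\}$ is $T_b+V_b$, where
\[
T_b=-\tfrac12\big(S_x^+S_{x+1}^-+S_x^-S_{x+1}^+\big),\qquad V_b=\tfrac\Delta4\,\sigma_b .
\]
We put $\theta=\tau\Delta/4$ and $\lambda=h\tau/2$, and take $\tau$ so small that $\tau,\theta\le1$.

\subsection{A dyadic factorization of the Gibbs operator}

Split $\Lambda$ repeatedly into halves. A resulting block $B$ with $|B|\ge2$ has halves $B_-,B_+$ and a middle bond $b(B)$. Its root $o(B)$ is the left end of that bond. Every bond of $\Lambda$ is the middle bond of exactly one block.

We distribute the Ising coupling $\theta$ of each bond among the blocks which contain it. For $b\subset B$ with $b\neq b(B)$, set
\[
\theta_{B,b}=\frac{c_0\,\theta}{\log^2\big(2+\operatorname{dist}(b,b(B))\big)} .
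\]
Here bonds are identified with their midpoints. The middle bonds of two blocks of lengths $2^j<2^{j'}$ are at least $2^{j-1}$ apart. Hence at most $3+\log_2d$ of the blocks containing $b$ have their middle bond within distance $d\ge1$ of $b$. For a small absolute constant $c_0$, the numbers $\theta_{B,b}$ therefore sum over $B$ to at most $\theta/2$. We give the rest to the block whose middle bond is $b$. Then
\[
\sum_{B\supset b}\theta_{B,b}=\theta,\qquad \theta/2\le\theta_{B,b(B)}\le\theta .
\]

Let
\[
G_B=\sum_{b\subset B}\theta_{B,b}\,\sigma_b+\lambda\sigma_{o(B)} .
\]
Let $R_B$ be the sum of those terms of the operators $G_{B'}$, $B'\supsetneq B$, which are supported in $B$. Define $\Omega_B=e^{-R_B}e^{\tau K_B}$. Thus $\Omega_\Lambda=e^{\tau K_\Lambda}$. For a single site, $\Omega_{\{x\}}$ is $e^{\lambda\sigma_x}$ or $e^{2\lambda\sigma_x}$. Since
\[
R_{B_-}+R_{B_+}=R_B+G_B-\theta\sigma_{b(B)},
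\]
we have the exact recursion
\begin{equation}\label{recursion}
\Omega_B=X_B\,\Omega_{B_-}\Omega_{B_+},\qquad X_B=(1+W)\,D\,e^{\lambda\sigma_o}.
\end{equation}
Here $o=o(B)$, $D=\exp(\sum_b\theta_{B,b}\sigma_b)$ and, with $K_0=K_{B_-}+K_{B_+}$,
\begin{equation}\label{W}
1+W=e^{-R_B}\,e^{\tau K_B}e^{-\tau K_0}\,e^{R_B}\,e^{-\theta\sigma_{b(B)}} .
\end{equation}

\subsection{The size of the errors}

In the next statement $h$, and with it $\lambda$, may be complex.

\begin{proposition}\label{prop:W}
One can choose $\tau$ and $\varepsilon_2,\varepsilon_3,\ldots$, depending only on $\Delta$, so that the following holds. Suppose that $|h|\tau\le1$ and $\|\Phi_I\|,\|\Psi_I\|\le\varepsilon_{|I|}$. Then for every block $B$, every stable $\varphi$ on $\A_B$ and every $Y\in\A_{\{o\}}$,
\[
|\varphi(WDY)|\le\tfrac1{10}\,\|Y\|\,|\varphi(D\pi_o^+)| .
\]
\end{proposition}

\begin{proof}
For intervals $I$ with $b(B)\subset I\subset B$, let
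\[
w(I)=\prod_{b\subset I,\ b\ne b(B)}\frac{C_0}{\theta_{B,b}} .
\]
Let $\|O\|_*$ be the infimum of $\sum_Iw(I)\|O_I\|$ over all decompositions $O=\sum_IO_I$ with $O_I\in\A_I$. This norm is submultiplicative. The product of the first four factors in \eqref{W} is the time-ordered exponential, over $0\le t\le\tau$, of
\[
k(t)=e^{-R_B}e^{tK_0}(K_B-K_0)e^{-tK_0}e^{R_B}.
\]
We claim that
\begin{equation}\label{claim}
k(t)=V_{b(B)}+\sum_IO_I(t)+k'(t),\qquad \sum_Iw(I)\|O_I(t)\|\le C,\qquad\|k'(t)\|_*\le C\tau,
\end{equation}
where each $O_I(t)$ ends in a hop.

Assume \eqref{claim} for the moment. As $\tau V_{b(B)}=\theta\sigma_{b(B)}$, we get
\[
\Big\|W-\int_0^\tau\sum_IO_I(t)\,dt\Big\|_*\le C\tau^2 .
\]
Lemma~\ref{lem:pin} then yields
\[
|\varphi(WDY)|\le C\,\frac{\tau\sqrt\theta+\tau^2}{\theta}\,\|Y\|\,|\varphi(D\pi_o^+)| .
\]
The prefactor is at most $C\sqrt\tau$, and the proposition follows for small $\tau$.

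\emph{The expansion.} We view $k(t)$ as the result of evolving $K_B-K_0$ for two units of time, first with the generator $tK_0$ and then with $-R_B$. The on-site fields have total strength at most $2$ per site. We remove them by passing to the interaction picture. This leaves $\sigma_b$ unchanged, multiplies the two summands of $T_b$ by bounded factors, and increases the norm of a term on $r$ sites by a factor at most $C^r$. The generator then consists of bond terms of type $T$ or $V$, with norm at most $C\tau$, and of perturbation terms, with norm at most $\tau C^r\varepsilon_r$.

Expand the evolution in time-ordered iterated commutators. Each starts from a term of $K_B-K_0$, whose interval contains $b(B)$. Each further term must meet the union $I$ of the preceding intervals. We call a step \emph{internal} if its term lies inside $I$, and \emph{expanding} otherwise.

An expanding step with a term on $r$ sites multiplies $w(I)$ by at most
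\[
\big(C\tau^{-1}\log^2(2+|I|+r)\big)^{r-1}\le C_r\,\tau^{1-r}\,|I|^{1/2}.
\]
For a bond term, the product of its norm and this factor is at most $C|I|^{1/2}$. Given $\tau$, we choose $\varepsilon_r$ so small that for a perturbation term this product is at most $\tau e^{-2r}|I|^{1/2}$. We also require that an initial perturbation term has weighted norm at most $\tau e^{-2r}$, and that $C^r\varepsilon_r\le e^{-2r}$. At most $2r$ intervals of length $r$ are available at each expanding step, and likewise for the initial term.

Consider histories with $m$ expanding steps. Let $\rho$ be the total length of the initial and the expanding terms; it bounds the length of the final interval. The terms inside an interval $I$ have total norm at most $C\tau|I|$. For small $\tau$, summing over the internal steps therefore contributes a factor at most $e^{C\tau\rho}\le e^{\rho/2}$. If at least one internal step is required, the factor is at most $e^{C\tau\rho}-1\le C'\tau e^{\rho/2}$.

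The expanding steps contribute $2^m$ from the commutators and $2^m/m!$ from the time integrals. Their factors $|I|^{1/2}$ multiply to at most $\rho^{m/2}\le\sqrt{m!}\,e^{\rho/2}$. The total factor $e^\rho$ is summable against the bounds $e^{-2r}$. Hence the weighted sum over all histories is at most
\[
C\sum_m \frac{C^m}{\sqrt{m!}}\le C .
\]
The same estimate gives the bound $C\tau$ for the histories which contain an internal step or a perturbation term. These form $k'(t)$.

\emph{The remaining histories.} These start from $T_{b(B)}$ or $V_{b(B)}$, and each step adds one new site. Suppose that the interval grows to the right at least once, the last time through the bond $b=\{x,x+1\}$. Then $x>o$. If this step uses $T_b$, the result anticommutes with $\sigma_{x+1}$. If it uses $V_b$, the identity
\[
[\sigma_x\sigma_{x+1},O]=[\sigma_x,O]\,\sigma_{x+1}
\]
shows that the result anticommutes with $\sigma_x$ and commutes with $\sigma_{x+1}$. Later steps on the left do not affect these properties, so the term ends in a hop.

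Suppose instead that the interval never grows to the right. If the history starts from $T_{b(B)}$, it ends in a hop with $y=o+1$. If it starts from $V_{b(B)}$ and has at least one step, the first step must be of type $T$, since otherwise the commutator vanishes. The argument above then applies to the last step on the left. Only $V_{b(B)}$ itself is left over, which proves \eqref{claim}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:LY}]
Take $\tau$ and $\varepsilon_r$ from Proposition~\ref{prop:W}. We first show that
\begin{equation}\label{XB}
\varphi(X_B)\ne0\qquad\text{for every nonzero stable $\varphi$ on $\A_B$.}
\end{equation}
Let $N=|\varphi(D\pi_o^+)|$, which is positive. Let $W(z)$ be defined by \eqref{W} with $(h,\Psi)$ replaced by $(zh,z\Psi)$. This is an entire function of $z$. Proposition~\ref{prop:W} applies to it for $|z|\le1/(h\tau)=1/(2\lambda)$.

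The operator $W(0)$ is even. So $\varphi((1+W(0))D\,\cdot)$ is stable by Lemma~\ref{lem:absorb}, and \eqref{field} gives
\[
\big|\varphi\big((1+W(0))De^{\lambda\sigma_o}\big)\big|\ge2\lambda\cdot\tfrac9{10}N .
\]
On the other hand, $|\varphi(W(z)De^{\lambda\sigma_o})|\le N/5$ on the disc $|z|\le1/(2\lambda)$, because $e^\lambda\le2$. By the Schwarz lemma,
\[
\big|\varphi\big((W(1)-W(0))De^{\lambda\sigma_o}\big)\big|\le2\lambda\cdot\tfrac25N .
\]
This proves \eqref{XB}.

Now let $\psi$ be a nonzero stable functional on $\A_\Lambda$, and let $\|Z\|<1$. The restriction of $\psi(\cdot\,\Gamma_Z)$ to $B$ is stable. By (a), it does not vanish on $\Pi_B$. Hence $\psi(X_B\Gamma_Z)\ne0$ by \eqref{XB}, which says that $\psi(X_B\,\cdot)$ is again nonzero and stable.

By \eqref{recursion}, $e^{\tau K_\Lambda}$ is a product of operators $X_B$, followed by a strictly positive field on every site. By (b), this last factor is a nonzero multiple of some $\Gamma_Z$ with $\|Z\|<1$. Start from the trace, and absorb the factors of $(e^{\tau K_\Lambda})^{\beta/\tau}$ one at a time, leaving out the very last one. The result is a nonzero stable functional. Its value on the last factor is $\tr e^{\beta K_\Lambda}$, which is therefore nonzero.
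\end{proof}

\section{Proofs of the absence of symmetry breaking}

From now on, $H$ is as in Theorem~\ref{thm:main2}, with $\varepsilon=\frac12\min_{j\le r}\varepsilon_j$. The interval $\Lambda$ runs through the sets $\{1,\dots,2^n\}$, and $E(\cdot)$ denotes the lowest eigenvalue. For even $p$, let $\G_p$ be the compact convex set of $p$-periodic ground states. We use the following standard facts \cite{BKR,BR}.
\begin{itemize}
\item Every ground state satisfies $\omega(H_\Lambda)\le E(H_\Lambda)+O(1)$.
\item For a finite-range $p$-periodic interaction, the $p$-periodic ground states are exactly the $p$-periodic states of minimal energy density. That density equals $\lim_\Lambda E(H_\Lambda)/|\Lambda|$.
\item The ergodic components of a state in $\G_p$ lie almost surely in $\G_p$.
\end{itemize}

\subsection{A bound on the curvature of the ground state energy}

Let $A$ and $F$ be self-adjoint neutral local operators, with $F$ even. For real $a_x$ with $|a_x|\le1$, put
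\[
A_\Lambda=\sum_xa_xA_x,\qquad F_\Lambda=\sum_{x\in p\Z}F_x,
\]
keeping only the translates supported in $\Lambda$. Define
\[
f_{\Lambda,h}(s)=\frac{E(H_\Lambda)-E\big(H_\Lambda-h(M_\Lambda+F_\Lambda+sA_\Lambda)\big)}{h|\Lambda|}.
\]

\begin{lem}\label{lem:curv}
There are $c,C>0$, depending only on $A$ and $\Delta$, such that $f_{\Lambda,h}(s)-Cs^2$ is concave on $[-c,c]$ for all sufficiently small $h$. If $A$ is even, $[-c,c]$ may be replaced by any bounded interval. The threshold for $h$ is independent of $\Lambda$ and $(a_x)$.
\end{lem}

\begin{proof}
Regard $A$ as supported in an interval of length $j\ge2$, and let $c=\tau\varepsilon_j/(2\|A\|)$. For small $h$, we may include $-hF_\Lambda$ in the interaction $\Phi$ of Theorem~\ref{thm:LY}. For complex $|s|\le2c$, we may take $\Psi_\Lambda=-hsA_\Lambda$. Thus, for $\beta\in\tau\mathbb N$ and $s_0\in[-c,c]$, the function
\[
u(s)=\frac1{h\beta|\Lambda|}\log\tr e^{-\beta(H_\Lambda-h(M_\Lambda+F_\Lambda+sA_\Lambda))}
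\]
is holomorphic in the disc $|s-s_0|<c$. If $A$ is even, this is true for all $s_0$ in any given bounded interval, because for small $h$ the term $-hs_0A_\Lambda$ can also be included in $\Phi$.

For self-adjoint $X,Y$ one has $|\tr e^{X+iY}|\le\tr e^X$. Hence $\operatorname{Re}u(s)-u(s_0)\le c\|A\|$ in that disc. The Borel--Carath\'eodory inequality gives $|u''(s_0)|\le4\|A\|/c$. Now let $\beta\to\infty$.
\end{proof}

Suppose that $a_x$ is the indicator function of $p\Z$, and let $m(\omega)=\omega(\sigma_1+\dots+\sigma_p)$. The variational principle for the energy density and compactness give
\begin{equation}\label{tangent}
\lim_{h\downarrow0}\lim_\Lambda\ p\,f_{\Lambda,h}(s)=\max_{\omega\in\G_p}\big[m(\omega)+\omega(F)+s\,\omega(A)\big].
\end{equation}

\subsection{Absence of dimerization for $\Delta>0$}

The constant $C$ in Lemma~\ref{lem:curv} does not depend on $F$. We use this freedom to select the extreme values of an order parameter.

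\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose that some self-adjoint, even, neutral $A$ is not constant on $\G_p$. After an affine change, $\omega(A)$ ranges over $[-1,1]$ as $\omega$ ranges over $\G_p$. Put
\[
A^{(\ell)}=\frac1\ell\sum_{j=0}^{\ell-1}A_{pj},\qquad F=\kappa\big((A^{(\ell)})^2-1\big),\qquad\kappa>0 .
\]
By Lemma~\ref{lem:curv}, the right side of \eqref{tangent}, minus $pCs^2$, is concave on $\mathbb R$ for all $\ell$ and $\kappa$.

As $\ell\to\infty$ along powers of two, $\omega((A^{(\ell)})^2)$ decreases to a limit $v(\omega)$. This limit is the average of $\omega'(A)^2$ over the ergodic components $\omega'$ of $\omega$, so $v\le1$ on $\G_p$. For a decreasing sequence of upper semicontinuous functions on a compact set, the maxima converge to the maximum of the limit. Letting first $\ell\to\infty$ and then $\kappa\to\infty$, the right side of \eqref{tangent} therefore converges to
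\[
\max_{\omega\in\G_p:\ v(\omega)=1}\big[m(\omega)+s\,\omega(A)\big]=\max\{m_++s,\ m_--s\},
\]
where $m_\pm=\max\{m(\omega):\omega\in\G_p,\ \omega(A)=\pm1\}$. This function has a convex corner. It cannot become concave upon subtracting $pCs^2$, a contradiction.

Any two periodic ground states lie in a common $\G_p$, and translates of ground states are ground states. The theorem follows.
\end{proof}

\subsection{Uniqueness and gaplessness at the isotropic point}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
\emph{Absence of N\'eel order.} Let $\omega\in\G_p$ be ergodic, and let $\mathbf n\in\mathbb R^3$ be its staggered magnetization per site. The operator
\[
\Big(\frac1\ell\sum_{x=1}^\ell(-1)^xS_x^3\Big)^2
\]
is even and neutral, and its expectation in $\omega$ tends to $n_3^2$ as $\ell\to\infty$. By Theorem~\ref{thm:main2}, this limit is the same for all rotations of $\omega$. Hence $\mathbf n=0$, and so $m=0$ on $\G_p$.

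Two consequences follow. First, by \eqref{tangent} with $F=0$,
\begin{equation}\label{zero}
\lim_{h\downarrow0}\lim_\Lambda f_{\Lambda,h}(0)=0 .
\end{equation}
Second, $\omega(M_\Lambda)/|\Lambda|\to0$ for every ground state $\omega$, since the limit points of the averages of its even translates lie in $\G_2$.

\emph{Parts 1 and 2.} Let $\omega,\omega'$ be any two ground states, and let $A$ be self-adjoint and neutral. Take $F=0$, and let $a_x$ be the sign of $\omega'(A_x)-\omega(A_x)$. Use $\omega'$ as a trial state for $f_{\Lambda,h}(s)$ and $\omega$ as a trial state for $f_{\Lambda,h}(-s)$. For fixed small $h$ and $0<s\le c$, Lemma~\ref{lem:curv} gives
\[
\frac s{|\Lambda|}\sum_{x\in\Lambda}|\omega'(A_x)-\omega(A_x)|-o(1)\le f_{\Lambda,h}(s)+f_{\Lambda,h}(-s)\le2f_{\Lambda,h}(0)+2Cs^2 .
\]
Let $|\Lambda|\to\infty$, then $h\to0$ using \eqref{zero}, and finally divide by $s$ and let $s\to0$. Since the summands are non-negative, the restriction to dyadic lengths can be dropped, and we obtain
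\begin{equation}\label{two}
\frac1L\sum_{x=1}^L|\omega'(A_x)-\omega(A_x)|\to0 .
\end{equation}

By rotation symmetry, \eqref{two} holds for every local $A$ which is invariant under the rotations about some axis. Such operators span all local operators. Indeed, the local operators form a sum of irreducible representations of integer spin, and each of these is spanned by the orbit of its vector of weight zero. So \eqref{two} holds for all local $A$, and two periodic ground states must coincide. A translation invariant ground state exists, so parts 1 and 2 follow.

\emph{Part 3.} We use the twist of \cite{LSM,AL}. Let
\[
U=\exp\Big(2\pi i\sum_{x=1}^\ell\frac x\ell\,S_x^3\Big),\qquad \bar S=\frac1\ell\sum_{x=1}^\ell S_x^3 .
\]
The translate of $U$ by one site is $-Ue^{-2\pi i\bar S}$. The state $\omega$ of part 1 is translation invariant and ergodic, with $\omega(S_x^3)=0$. Hence
\[
|\omega(U)|\le\pi\,\omega(\bar S^2)^{1/2}\to0\qquad(\ell\to\infty).
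\]
All terms of $H$ are neutral, so $U^*[H,U]+U[H,U^*]$ is a sum of $O(\ell)$ terms of norm $O(\ell^{-2})$. Both summands have non-negative expectation in $\omega$. Thus $\omega(U^*[H,U])=O(1/\ell)$, and \eqref{gap} fails for $\omega$.

Finally, suppose that some ground state $\omega'$ satisfied \eqref{gap}. Its translates would satisfy it with the same $\gamma$, and so would their weak limits. By \eqref{cesaro} and a diagonal argument, $\omega$ is such a limit. This is a contradiction.
\end{proof}

\section*{Postscript -- the reach of the argument}

In the field-theoretic picture of \cite{Hal}, dimerization is prevented by the sign of a marginal coupling. Theorem~\ref{thm:LY} provides a substitute for that sign. It can be checked at the scale of the lattice, and it is then inherited by all larger scales because stability is preserved under products.

The argument has limits. The neighborhood it produces is very small, and says nothing about the value $0.2411$. It gives no critical exponents. For $0<\Delta<1$ it excludes dimerization but not N\'eel order, so gaplessness is obtained only at the isotropic point. Time reversal symmetry is used in an essential way in Lemma~\ref{lem:absorb}. Finally, inequality \eqref{CS} comes from the Jordan--Wigner fermions, so higher spins are not covered.

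\end{document}
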